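\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{pr}[thm]{Proposition}
\newtheorem{df}[thm]{Definition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\qed}{\hfill{\rule{7pt}{7pt}}\medskip}
\newcommand{\cO}{{\cal O}}
\newcommand{\fT}{{\mathfrak T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\CH}{{\rm CH}}
\newcommand{\cl}{{\rm cl}}

\begin{document}

\title{The $p$-adic cycle class map\\ for one-cycles on a semistable scheme}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study one-cycles modulo $p^n$ on a projective strictly semistable scheme over the integers of a $p$-adic field. We prove that the cycle class map to the cohomology of the $p$-adic \'etale Tate twist is bijective if $p$ is odd or if the relative dimension is at most $2$. In the remaining case, we show that its kernel is killed by $2$. The proof rests on a reciprocity law for curves that exist only modulo a power of $p$.
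\end{abstract}

Let $K$ be a finite extension of ${\mathbb Q}_p$ and let $X$ be a projective strictly semistable scheme of relative dimension $d$ over $\cO_K$. For a prime $\ell\ne p$, S.~Saito and Sato proved in \cite{SS1} that the cycle class map identifies the Chow group of one-cycles $\CH_1(X)/\ell^n$ with $H^{2d}(X,\mu_{\ell^n}^{\otimes d})$. At the prime $p$, the coefficients are replaced by the $p$-adic \'etale Tate twist of \cite{Sa}, and the cycle class map reads
\begin{equation}
\cl:\CH_1(X)/p^n\longrightarrow H^{2d}(X,\fT_n(d)).
\label{eqcl}
\end{equation}
They proved its surjectivity in \cite{SS2} and left the injectivity open. For smooth $X$, Kerz, Esnault and Wittenberg proposed in \cite{KEW} a closely related conjecture, which describes $\CH_1(X)/p^n$ by the Milnor $K$-cohomology of the infinitesimal neighborhoods of the closed fiber. The surjectivity in their conjecture, and its relation with (\ref{eqcl}), are due to L\"uders \cite{Lu}.

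We prove in Theorem \ref{thmmain} that (\ref{eqcl}) is bijective for every odd $p$, with no restriction on $d$ or on the ramification of $K$. It is also bijective for $p=2$ if $d\le 2$. For $p=2$ and $d\ge 3$ we fall short of injectivity, and prove only that the kernel is killed by $2$. Outside this case, we deduce the conjecture of \cite{KEW} for the Nisnevich topology in Corollary \ref{corKEW}, and a cohomological presentation of $\CH_0(X_K)/p^n$ in Corollary \ref{corCH0}.

Following Bloch's appendix to \cite{EW} and \cite{KEW}, we lift zero-cycles to one-cycles on $X$. Modulo $p^n$, the class of a lifting is not determined by the closed fiber, but it is determined by an explicit thickening. The difficulty is that curves and vector bundles on the thickening need not lift to $X$. We show in Proposition \ref{prrec} that a curve on a thickening of about twice the order nevertheless gives relations in $\CH_1(X)/p^n$. For this, we complete it to a curve that does lift. The error is concentrated at the new double points, where it is a sum of differences of congruent points.

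The reciprocity law implies in Proposition \ref{prK0} that, up to a factor $(d-1)!$, the class of a one-cycle modulo $p^n$ is detected by the Grothendieck group of the thickening. The use of degeneracy loci in this step goes back to Levine's work \cite{Le} on singular varieties. We compare the Grothendieck group with the target of (\ref{eqcl}) by a theorem of L\"uders and Morrow \cite{LM}. Finally, a Lefschetz argument, as in \cite{SS1}, reduces the problem to $d\le 3$ and lowers the factor to $2$.

\tableofcontents

\section*{Notation}

We write $\cO=\cO_K$, and $\pi$, $k$ and $e$ denote a prime element, the residue field and the absolute ramification index. For an $\cO$-scheme $S$, we put $S_j=S\otimes\cO/\pi^j$. We fix integers $n\ge 1$ and
$$m>ne+\frac e{p-1},\qquad M=2m+1.$$
The letter $X$ denotes a scheme satisfying the following condition.
\begin{itemize}
\item[(S)] $X$ is connected and projective over $\cO$, and is Zariski locally \'etale over $\cO[T_0,\ldots,T_d]/(T_0\cdots T_r-\pi)$ for a fixed $d\ge1$ and some $0\le r\le d$.
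\end{itemize}
The closed fiber $X_1$ is denoted by $Y$, and $\cO(1)$ is an ample invertible sheaf on $X$. For Chow groups and Chern classes over $\cO$, we refer to \cite{Fu} Chapter 20.

We fix a prime $\ell\neq p$. To {\em enlarge} $K$ means to replace it by an unramified extension of $\ell$-power degree, and $X$ by the base change, whose connected components are treated separately. The pull-back is injective on $\CH_1(X)/p^n$, since its composition with the push-forward is multiplication by the degree. An element of a finitely generated $\cO$-module $V$ is {\em general} if its image lies in a suitable dense open subset of the affine space $V/\pi V$. General elements exist after enlarging $K$, and we do this without further mention.

We use Bertini's theorem in the following form, which follows in any characteristic from a dimension count.
\begin{itemize}
\item[(B)] Let ${\cal F}$ be a vector bundle of rank $r$ on a scheme $S$ of finite type over $k$, generated by a finite dimensional space $V$ of sections. Let $u:\cO_S^s\to{\cal F}$ be given by a general element of $V^s$, where $s\le r$. Then the locus where ${\rm rank}\ u\le s-j$ has dimension at most $\dim S-j(r-s+j)$. If $S$ is smooth and $V$ generates the $1$-jets of ${\cal F}$, the subscheme defined by the $s$-minors is smooth of codimension $r-s+1$ at the points where the rank is $s-1$.
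\end{itemize}

\section{Cycles modulo a power of $\pi$}

We show in \S1.1 that points of $X_m$ have well-defined classes in $\CH_1(X)/p^n$. The reciprocity law is proved in \S1.2. In \S1.3, we show that these classes suffice to represent all one-cycles.

\subsection{Congruent points}

\begin{df}
An \'etale point of $X$ is a connected closed subscheme $Z\subset X$ that is finite and \'etale over $\cO$.
\end{df}

Since $X$ is regular, an \'etale point lies in the smooth locus of $X$ over $\cO$.

\begin{lm}\label{lmPic}
Let $D$ be a proper flat scheme over $\cO$. The kernel of ${\rm Pic}(D)\to{\rm Pic}(D_m)$ is contained in $p^n{\rm Pic}(D)$.
\end{lm}
{\it Proof.}
By Grothendieck's existence theorem, we may replace $D$ by its formal completion $\widehat D$. The kernel is the image of $H^1(\widehat D,1+\pi^m\cO_{\widehat D})$. Since $m-ne>e/(p-1)$, the formula $u\mapsto\exp(p^{-n}\log u)$ defines a homomorphism $1+\pi^m\cO_{\widehat D}\to\cO_{\widehat D}^\times$. Its $p^n$-th power is the inclusion.
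\qed

\begin{lm}\label{lmcong}
If \'etale points $Z,Z'$ of $X$ satisfy $Z_m=Z'_m$, then $[Z]=[Z']$ in $\CH_1(X)/p^n$.
\end{lm}
{\it Proof.}
Let $x$ be the common closed point and let $t_1,\ldots,t_d$ generate the ideal of $Z$ in $A=\cO_{X,x}$. Then $\pi,t_1,\ldots,t_d$ is a regular system of parameters. We may assume that $Z\ne Z'$ and that $t_1$ has the smallest valuation on $Z'$ among the $t_i$. For $i\ge2$, choose $a_i\in A$ such that $t_i-a_it_1$ vanishes on $Z'$.

Let $D\subset X$ be the closure of ${\rm Spec}\ A/(t_2-a_2t_1,\ldots,t_d-a_dt_1)$. It is a proper flat curve over $\cO$, smooth at $x$, on which $Z$ and $Z'$ are relative Cartier divisors. The sheaf $\cO_D(Z-Z')$ is trivial on $D_m$. We apply Lemma \ref{lmPic} and push forward to $X$.
\qed

Let $W\subset X_M$ be a closed subscheme, \'etale over $\cO/\pi^M$ and contained in the smooth locus. It lifts to a disjoint union of \'etale points of $X$. By Lemma \ref{lmcong}, the class
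$$\lambda(W)\in\CH_1(X)/p^n$$
of a lifting depends only on $W$.

\subsection{A reciprocity law}

\begin{pr}\label{prrec}
Let $T$ be a scheme of relative dimension $c+1\ge2$ satisfying {\rm (S)}. Let $C\subset T_M$ be a regularly immersed closed subscheme of codimension $c$, flat over $\cO/\pi^M$. Let $C^\circ\subset C_1$ be a dense open subset along which both $C_1$ and $T_1$ are smooth.

Let $W_0,W_1\subset C$ be disjoint divisors, \'etale over $\cO/\pi^M$ and supported in $C^\circ$. If $W_0-W_1$ is the divisor of a meromorphic function $f$ on $C$, then
$$\lambda(W_0)=\lambda(W_1)\quad\text{in }\CH_1(T)/p^n.$$
\end{pr}
{\it Proof.}
First, we construct a relative curve $D\subset T$ containing $C$. The ideal ${\cal I}\subset\cO_{T_M}$ of $C$ is flat over $\cO/\pi^M$. For $a$ large, take general sections $g_1,\ldots,g_c$ of ${\cal I}(a)$. By Serre's vanishing theorem and (B), their common zero locus has dimension at most $1$. For the same reason, the determinant of
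$$(g_1,\ldots,g_c):\cO_{C_1}^c\longrightarrow({\cal I}/{\cal I}^2)(a)\otimes k$$
vanishes only on a finite set $\Sigma\subset C^\circ\setminus(W_0\cup W_1)$, and its zeros are simple. We lift the $g_i$ to sections of $\cO(a)$ on $T$, keeping the notation, and let $D$ be their zero scheme. Since $T_1$ is Cohen-Macaulay, $D$ is a flat curve over $\cO$ with Cohen-Macaulay fibers.

By Nakayama's lemma, $D_M$ equals $C$ in a neighborhood of $C\setminus\Sigma$. Hence $C\setminus\Sigma$ is open and closed in $D_M\setminus\Sigma$. Let $\varphi$ be the meromorphic function on $D_M$ equal to $f$ on $C\setminus\Sigma$ and to $1$ on $D_M\setminus C$. Outside $\Sigma$, its divisor is $W_0-W_1$. Since $D$ is smooth along $W_0\cup W_1$, these lift to divisors $Z_0,Z_1\subset D$ \'etale over $\cO$.

Next, we compute the divisor of $\varphi$ at $x\in\Sigma$. Put $A=\cO_{T,x}$ and trivialize $\cO(a)$ at $x$. The determinant has a simple zero, so after renumbering, the ideal of $C$ in $A/\pi^M$ is generated by $g_1,\ldots,g_{c-1}$ and one more element $y$. We can therefore choose $y,u,h\in A$ such that
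$$g_c\equiv uy-\pi^Mh \pmod{(g_1,\ldots,g_{c-1})}.$$
The restriction of $u$ to $C_1$ is the determinant up to a unit. Thus $\pi,g_1,\ldots,g_{c-1},u,y$ is a regular system of parameters of $A$, and
$$\widehat\cO_{D,x}=\cO'[[u,y]]/(uy-\pi^Mh),$$
where $\cO'$ is the unramified extension of $\cO$ with residue field $k(x)$.

The punctured spectrum of $\cO_{D_M,x}$ consists of the branch $y=0$, which lies in $C$, and the branch $u=0$. Let $w\in A^\times$ lift $f\in\cO_{C,x}^\times$. Checking on the two branches, we find
\begin{equation}
\varphi=\frac{wu+y}{u+y}.
\label{eqphi}
\end{equation}

For $v\in\{1,w\}$, let $\Delta_x^v\subset{\rm Spec}\ \cO_{D,x}$ be defined by
$$vu+y=\pi^m.$$
Its closed fiber has length $2$ over $k(x)$. Since $\cO$ is complete, $\Delta^v_x$ is a Cartier divisor on $D$, finite flat of degree $2$ over $\cO'$. By (\ref{eqphi}), the Cartier divisor
\begin{equation}
Z_0-Z_1+\sum_{x\in\Sigma}(\Delta_x^w-\Delta_x^1)
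\label{eqdiv}
\end{equation}
restricts on $D_m$ to the divisor of $\varphi$. By Lemma \ref{lmPic}, its class in $\CH_1(T)/p^n$ is zero.

It remains to prove $[\Delta_x^w]=[\Delta_x^1]$ in $\CH_1(T)/p^n$. We substitute $u=\pi^mu'$ and $y=\pi^my'$. As $M=2m+1$, the equations of $\Delta_x^v$ become
$$u'y'=\pi h,\qquad vu'+y'=1.$$
Modulo $\pi$, the unit $v$ is now a constant $\bar v$. The solutions are $(0,1)$ and $(\bar v^{-1},0)$, and the Jacobian $y'-\bar vu'$ is $\pm1$ at both. By Hensel's lemma, the cycle of $\Delta_x^v$ is the sum of two \'etale points on which $u\equiv y\equiv0\bmod\pi^m$. The four \'etale points obtained for $v=1$ and $v=w$ have the same reduction modulo $\pi^m$. By Lemma \ref{lmcong}, they have the same class, and (\ref{eqdiv}) gives $[Z_0]=[Z_1]$.
\qed

\subsection{A moving lemma}

The following is a variant of the moving lemmas in \cite{GLL} and \cite{KEW}.

\begin{lm}\label{lmmove}
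Assume $d\ge2$ and let $U\subset Y$ be a dense open subset. After enlarging $K$, any given element of $\CH_1(X)$ is represented by a linear combination of pairwise disjoint \'etale points whose closed points lie in $U$.
\end{lm}
{\it Proof.}
We may assume that $U$ is smooth. Since we can remove from $U$ the points already used, it is enough to treat an integral curve $\Gamma\subset X$. Embed its normalization $\widetilde\Gamma$ in $T=X\times{\mathbf P}^N$ over $X$, with $N\ge1$, and let ${\cal J}$ be its ideal. The conormal sheaf is locally free of rank $d+N$. For $a$ large, let $D$ be the zero scheme of $d+N-1$ general sections of ${\cal J}(a)$.

By (B), the sections are linearly independent in every fiber of the conormal sheaf, and $\dim D_1\le1$. Hence $D$ is a flat curve over $\cO$ with Cohen-Macaulay fibers, and it is regular along $\widetilde\Gamma$. In particular $\widetilde\Gamma$ is a Cartier divisor on $D$. For $b$ large, general sections of $\cO_D(\widetilde\Gamma)(b)$ and $\cO_D(b)$ define disjoint divisors $\Delta,\Delta'$ flat over $\cO$. The push-forward of $\Delta-\Delta'$ to $X$ is rationally equivalent to $\Gamma$. This reduces the assertion to the case where $\Gamma$ is flat over $\cO$.

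In that case, $\widetilde\Gamma_1$ is finite. By (B), outside a finite set, $D_1$ is smooth and contained in $U\times{\mathbf P}^N$. Consider the subschemes of length $2$ of $T_1\setminus\widetilde\Gamma_1$ contained in a fiber of $T_1\to Y$. They form a family of dimension $d+2N$, and each imposes two conditions on a section of ${\cal J}(a)$. Those lying in $D_1$ form a family of dimension at most
$$d+2N-2(d+N-1)=2-d\le0.$$
Thus there is a smooth dense open subset $D^\circ\subset D_1$ such that $D^\circ\to U$ is a monomorphism. For general $\Delta$ and $\Delta'$, the closed fibers are reduced and lie in $D^\circ$. Then $\Delta\amalg\Delta'$ is finite \'etale over $\cO$, and its map to $X$ is a closed immersion.
\qed

\section{Vector bundles on a thickening}

We turn an equality in $K_0(X_M)$ into a chain of deformations of vector bundles in \S2.1. In \S2.2, we apply the reciprocity law to the curves swept out by their degeneracy loci.

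\subsection{Deformations over the projective line}

Let $\sim$ be the equivalence relation on vector bundles on $X_M$ generated by isomorphisms and by ${\cal F}_0\sim{\cal F}_1$, where ${\cal F}_0,{\cal F}_1$ are the fibers at $0$ and $1$ of a vector bundle on $X_M\times{\mathbf P}^1$. It is compatible with direct sums.

\begin{lm}\label{lmsim}
Let ${\cal E},{\cal E}'$ be vector bundles on $X_M$ with the same class in $K_0(X_M)$. Then ${\cal E}\oplus{\cal L}\sim{\cal E}'\oplus{\cal L}$, where ${\cal L}=\cO(-a)^{\oplus N}$ for some $a$ and some $N\ge d$.
\end{lm}
{\it Proof.}
An exact sequence $0\to{\cal A}\to{\cal B}\to{\cal C}\to0$ of vector bundles gives ${\cal B}\sim{\cal A}\oplus{\cal C}$. Indeed, pull it back to $X_M\times{\mathbf P}^1$ and push it out along the map ${\cal A}\to{\cal A}\boxtimes\cO_{{\mathbf P}^1}(1)$ defined by the divisor $0$.

By the definition of $K_0$, there are exact sequences $0\to{\cal A}_i\to{\cal B}_i\to{\cal C}_i\to0$ for $i=1,2$ with
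$${\cal E}\oplus{\cal B}_1\oplus{\cal A}_2\oplus{\cal C}_2\simeq{\cal E}'\oplus{\cal B}_2\oplus{\cal A}_1\oplus{\cal C}_1.$$
Hence ${\cal E}\oplus{\cal G}\sim{\cal E}'\oplus{\cal G}$ for ${\cal G}={\cal B}_1\oplus{\cal B}_2$. Choose a surjection ${\cal L}\to{\cal G}$ with ${\cal L}$ as in the statement, and let ${\cal G}'$ be its kernel. We add ${\cal G}'$ to both sides and use ${\cal G}\oplus{\cal G}'\sim{\cal L}$.
\qed

\subsection{The Chern class $c_d$}

\begin{pr}\label{prK0}
Let $z=\sum_in_iZ_i$ be a linear combination of \'etale points of $X$. If $\sum_in_i[\cO_{Z_{i,M}}]=0$ in $K_0(X_M)$, then $(d-1)!\cdot z=0$ in $\CH_1(X)/p^n$.
\end{pr}
{\it Proof.}
Write $\sum_in_i[\cO_{Z_i}]=[{\cal E}]-[{\cal E}']$ with vector bundles on $X$. The $Z_i$ are flat over $\cO$, so ${\cal E}$ and ${\cal E}'$ have the same class in $K_0(X_M)$. Take ${\cal L}$ as in Lemma \ref{lmsim} and regard it as a bundle on $X$. For an integer $b$, put
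$${\cal P}=({\cal E}\oplus{\cal L})(b),\qquad{\cal P}'=({\cal E}'\oplus{\cal L})(b).$$
They have the same rank $r\ge d$.

For an \'etale point $Z$, the Chern classes of $\cO_Z(b)\simeq\cO_Z$ in positive degrees vanish on $X\setminus Z$. By the localization sequence, $c_j(\cO_Z)=0$ for $0<j<d$, and $c_d(\cO_Z)$ is a multiple of $[Z]$. Taking degrees on the generic fiber, we see from \cite{Fu} Example 15.3.1 that the multiple is $(-1)^{d-1}(d-1)!$. The Whitney formula gives
\begin{equation}
c_d({\cal P})-c_d({\cal P}')=(-1)^{d-1}(d-1)!\cdot z.
\label{eqcd}
\end{equation}
We show that the left side vanishes modulo $p^n$ for $b$ large.

Glue the families given by Lemma \ref{lmsim} to a vector bundle on $X_M\times B$. Here $B$ is a chain of projective lines, in which the point $1$ of each line is identified with the point $0$ of the next. We call these points and the two ends of the chain the marked points. Twisting by the $b$-th power of the ample sheaf $\cO(1)\boxtimes\cO_B(1,\ldots,1)$, we obtain a bundle ${\cal F}$ whose fibers at the ends are ${\cal P}|_{X_M}$ and ${\cal P}'|_{X_M}$. For $b$ large, the global sections of ${\cal F}$ generate its $1$-jets on each copy of $Y\times{\mathbf P}^1$, and every section of ${\cal P}$ or ${\cal P}'$ on $X_M$ lifts to $X$.

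Take $s=r-d+1$ general sections of ${\cal F}$, and consider the subscheme defined by the $s$-minors of $\cO^s\to{\cal F}$. Let $C$ be its restriction to one of the copies of $X_M\times{\mathbf P}^1$. By (B), we have the following.
\begin{itemize}
\item[(1)] The rank is everywhere at least $s-1$, since $2(d+1)>d+1$. Hence $C$ is locally defined by $d$ equations.
\item[(2)] The closed fiber $C_1$ meets ${\rm Sing}(Y)\times{\mathbf P}^1$ in a finite set and is a smooth curve elsewhere.
\item[(3)] The fibers of $C_1$ over $0$ and $1$ are finite and reduced, and avoid ${\rm Sing}(Y)$.
\end{itemize}
Since $Y\times{\mathbf P}^1$ is Cohen-Macaulay, (1) and (2) imply that $C$ is regularly immersed and flat over $\cO/\pi^M$. By (1) and (3), its fibers $W_0,W_1$ over $0$ and $1$ are \'etale over $\cO/\pi^M$. We have $W_0-W_1={\rm div}(t/(t-1))$, where $t$ is the coordinate of ${\mathbf P}^1$. Applying Proposition \ref{prrec} to $T=X\times{\mathbf P}^1$ and pushing forward, we get $\lambda(W_0)=\lambda(W_1)$ in $\CH_1(X)/p^n$.

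Consequently, $\lambda$ takes the same value on the degeneracy loci over all marked points. At the two ends, we lift the sections to $X$. Their degeneracy loci on $X$ are \'etale over $\cO$ and represent $c_d({\cal P})$ and $c_d({\cal P}')$ by \cite{Fu} \S14.4. Thus these two classes agree modulo $p^n$, and we conclude by (\ref{eqcd}).
\qed

\section{The cycle class map}

In \S3.1, we state the cohomological results that we use. We show in \S3.2 that the kernel of (\ref{eqcl}) is killed by $(d-1)!$. After studying hypersurface sections in \S3.3, we prove the main theorem in \S3.4.

\subsection{$p$-adic \'etale Tate twists}

Let $i:Y\to X$ and $j:X_K\to X$ be the immersions. We use the following known facts.

\begin{itemize}
\item[(T1)] (\cite{Sa}.) For an \'etale point $Z$, the class $\cl(Z)$ is the image of the usual fundamental class of $Z_K$ under
$$H^{2d}_{Z_K}(X_K,\mu_{p^n}^{\otimes d})\xleftarrow{\ \sim\ }H^{2d}_Z(X,\fT_n(d))\longrightarrow H^{2d}(X,\fT_n(d)).$$
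There is a perfect pairing of finite groups
$$H^{2d}(X,\fT_n(d))\times H^3_Y(X,\fT_n(1))\longrightarrow\Z/p^n.$$
By the projection formula, its value at $(\cl(Z),\beta)$ is the invariant of $\beta|_Z\in H^3_{Z_1}(Z,\fT_n(1))={\rm Br}(Z_K)[p^n]$.

\item[(T2)] (\cite{Sa} \S4.) We have $\fT_n(1)={\mathbf G}_m\otimes^L\Z/p^n[-1]$. Let $Y^{(1)},Y^{(2)},\ldots$ be the irreducible components of $Y$ and put $\nu=\bigoplus_\alpha(\Z/p)_{Y^{(\alpha)}}$. The non-zero cohomology sheaves of $Ri^!\fT_1(1)$ are $\nu$ in degree $2$ and $i^*R^qj_*\mu_p$ in degree $q+1$ for $q\ge2$.

\item[(T3)] (\cite{SS2} Theorem 1.3.1.) The map (\ref{eqcl}) is surjective for every $n$.

\item[(T4)] (\cite{BM} Theorem 5.8.) The complex $\fT_n(r)$ is the syntomic complex $\Z/p^n(r)$ of $X$. Syntomic complexes are multiplicative and functorial for all schemes. They equal $\mu_{p^n}^{\otimes r}$ where $p$ is invertible, and $W_n\Omega^r_{\log}[-r]$ on regular ${\mathbb F}_p$-schemes.

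\item[(T5)] (\cite{LM} Theorem 3.1, \cite{AMMN} Theorems 5.1 and 5.2.) Let $A$ be a noetherian henselian local ring whose residue field $F$ has characteristic $p$. Then $H^q(A,\Z/p^n(d))$ vanishes for $q>d+1$, and maps isomorphically to $H^1(F,W_n\Omega^d_{\log})$ for $q=d+1$. If $F$ is infinite, the symbol map $K^{\rm M}_d(A)/p^n\to H^d(A,\Z/p^n(d))$ is bijective.

\item[(T6)] Let $V$ be a smooth projective variety of dimension $d$ over $k$ and let $\varepsilon:V_{\rm et}\to V_{\rm Nis}$ be the canonical morphism. Then
$$H^{d-a}(V_{\rm Nis},R^1\varepsilon_*W_n\Omega^d_{\log})=0\quad\text{for }a=1,2.$$
Indeed, by the Gersten resolution \cite{GS}, \cite{CHK}, this is the Kato homology of $V$ in degree $a$ with coefficients $\Z/p^n$. The Kato homology with coefficients ${\mathbb Q}_p/\Z_p$ vanishes in degrees $1,2,3$ by a theorem of Suwa \cite{Su}; see also \cite{JS}.

\item[(T7)] (\cite{KS} Theorem 2.5.) The group $H^d(Y_{\rm Nis},K^{\rm M}_{d,Y})$ is generated by the classes of smooth closed points of $Y$.
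\end{itemize}

\subsection{Milnor $K$-cohomology}

In this subsection, we assume $d\ge2$. Let ${\cal K}$ be the pull-back to $Y_{\rm Nis}$ of the Milnor $K$-sheaf $K^{\rm M}_{d,X}$. Its stalk at $y$ is $K^{\rm M}_d(\cO^h_{X,y})$. We put
$$H=H^d(Y_{\rm Nis},{\cal K}),\qquad H_j=H^d(Y_{\rm Nis},K^{\rm M}_{d,X_j}).$$
The functor $H^d(Y_{\rm Nis},-)$ is right exact, so the maps $H\to H_M\to H_1$ are surjective. The next lemma follows the argument of \cite{Lu}.

\begin{lm}\label{lmH}
The symbol map induces an isomorphism $H/p^n\to H^{2d}(X,\fT_n(d))$.
\end{lm}
{\it Proof.}
Put ${\cal C}=R\varepsilon_*i^*\fT_n(d)$ on $Y_{\rm Nis}$. By proper base change, the target is $H^{2d}(Y_{\rm Nis},{\cal C})$. The stalks of the cohomology sheaves ${\cal H}^q$ of ${\cal C}$ are described by (T5), and ${\cal H}^q=0$ for $q>d+1$.

At a point of $Y$ that is not generic, the residue field has transcendence degree less than $d$, so $W_n\Omega^d_{\log}$ vanishes on its \'etale site. Comparing stalks by (T5), we obtain an isomorphism
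$${\cal H}^{d+1}\longrightarrow\bigoplus_\alpha R^1\varepsilon_*W_n\Omega^d_{Y^{(\alpha)},\log}.$$
By (T6), this sheaf has no cohomology in degrees $d-2$ and $d-1$. Hence
$$H^d(Y_{\rm Nis},{\cal H}^d)=H^{2d}(Y_{\rm Nis},\tau_{\le d}{\cal C})=H^{2d}(Y_{\rm Nis},{\cal C}).$$

By (T5), the kernel and the cokernel of ${\cal K}/p^n\to{\cal H}^d$ have zero stalks at all non-closed points. Such sheaves are direct sums of sheaves supported at closed points, and have no higher Nisnevich cohomology. Since $d\ge2$, the map is an isomorphism on $H^d$.
\qed

Let $Z$ be an \'etale point. Choose generators $f_1,\ldots,f_d$ of its ideal on a Zariski neighborhood of $Z$. Let
$$\kappa(Z)=\partial\{f_1,\ldots,f_d\}\in H,$$
where $\partial$ is the iterated Mayer-Vietoris boundary for the open subsets $\{f_a\ne0\}$, followed by the map forgetting the support. Any choice of generators will do in what follows. We extend $\kappa$ by linearity. The image of $\kappa(Z)$ in $H_1$ is, up to sign, the class of the closed point $Z_1$.

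The map from Milnor to Quillen $K$-theory and the edge map of the Nisnevich descent spectral sequence (\cite{TT} Theorem 10.8) define a homomorphism $H_M\to K_0(X_M)$.

\begin{lm}\label{lmkappa}
Up to signs depending only on $d$, the following hold.

1. The image of $\kappa(Z)$ in $H^{2d}(X,\fT_n(d))$ is $\cl(Z)$.

2. The image of $\kappa(Z)$ in $K_0(X_M)$ is $[\cO_{Z_M}]$.
\end{lm}
{\it Proof.}
The boundary $\partial$ is defined for any complex or sheaf of spectra satisfying descent. It is natural and compatible with products. On $\{f_1\cdots f_d\ne0\}$, the symbol defines a class in degree $d$ of $\tau_{\le d}{\cal C}$, and an element of $\pi_d$ of the $d$-connective cover of the $K$-theory sheaf. The edge maps above are induced by these truncations. Therefore the two images of $\kappa(Z)$ are the products of the classes with support $\partial(f_a)$, computed in syntomic cohomology and in $K$-theory respectively.

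1. The product lies in $H^{2d}_Z(X,\fT_n(d))$. On the generic fiber, it is the product of the classes of the divisors of the $f_a$, hence the fundamental class of $Z_K$. We conclude by (T1).

2. The element $\partial(f_a)$ is the class of the complex $f_a:\cO_{X_M}\to\cO_{X_M}$. The product is the class of the Koszul complex, which resolves $\cO_{Z_M}$.
\qed

\begin{pr}\label{prfact}
The kernel of {\rm (\ref{eqcl})} is killed by $(d-1)!$.
\end{pr}
{\it Proof.}
We first claim that, after enlarging $K$, any given $w\in H$ has the same image in $H_M$ as $\kappa(z')$ for a linear combination $z'$ of \'etale points.

The kernel of $K^{\rm M}_{d,X_M}\to K^{\rm M}_{d,Y}$ is generated by the symbols with an entry in $1+\pi\cO_{X_M}$. Hence it is killed by a power $p^a$ depending only on $M$, and so is the kernel of $H_M\to H_1$. By (T3) and Lemmas \ref{lmmove}, \ref{lmH} and \ref{lmkappa}.1, applied with $a$ in place of $n$, we can write $w=\kappa(z_1)+p^aw_1$. Every smooth closed point of $Y$ lifts to an \'etale point. Thus, by (T7), $w_1$ has the same image in $H_1$ as some $\kappa(z_2)$. The claim holds with $z'=z_1+p^az_2$.

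By Lemma \ref{lmmove}, we may represent an element of the kernel of (\ref{eqcl}) by a linear combination $z$ of \'etale points. By Lemmas \ref{lmH} and \ref{lmkappa}.1, we have $\kappa(z)=p^nw$ for some $w\in H$. With $z'$ as in the claim, $\kappa(z-p^nz')$ vanishes in $H_M$. By Lemma \ref{lmkappa}.2, the cycle $z-p^nz'$ satisfies the assumption of Proposition \ref{prK0}. Hence $(d-1)!\cdot z=0$ in $\CH_1(X)/p^n$.
\qed

\subsection{Hypersurface sections}

Let $X'\subset X$ be the zero scheme of a section of $\cO(a)$, and assume that it is transversal to every intersection of irreducible components of $Y$. We call it a transversal hypersurface of degree $a$. For $d\ge2$, it satisfies (S). Let $Y'$ be its closed fiber.

Let $\omega^q_Y$ be the locally free sheaf of logarithmic $q$-forms of $Y$ over the standard log point. Let $Z^q$, $B^q$ and $\omega^q_{\log}$ be its \'etale subsheaves of closed forms, of exact forms and of sums of products of logarithmic derivatives. If ${\cal A}$ denotes a sheaf defined on both $Y$ and $Y'$ together with a restriction map, we write $H^i(Y,Y';{\cal A})$ for the cohomology of the mapping fiber of $R\Gamma(Y_{\rm et},{\cal A})\to R\Gamma(Y'_{\rm et},{\cal A})$.

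Since $Y$ is Cohen-Macaulay, Serre duality gives an integer $a_0\ge1$ such that, for all $a\ge a_0$, $i<d$, $q$ and $\alpha$,
\begin{equation}
H^i(Y,\omega_Y^q(-a))=0,\qquad H^i(Y^{(\alpha)},\cO(-a))=0.
\label{eqvan}
\end{equation}
The same $a_0$ works after enlarging $K$.

\begin{lm}\label{lmrel}
Assume $d\ge2$ and let $X'$ be a transversal hypersurface of degree $a\ge a_0$.

1. If ${\cal A}$ is one of $\omega^q,Z^q,B^q,\omega^q_{\log}$, then $H^i(Y,Y';{\cal A})=0$ for $i+q<d$.

2. We have $H^i(Y,Y';\nu)=0$ for $i<d$.
\end{lm}
{\it Proof.}
1. By (\ref{eqvan}), we have $H^i(Y',\omega^q_Y(-ta)|_{Y'})=0$ for $i<d-1$ and $t\ge1$. Transversality gives an exact sequence
$$0\longrightarrow\omega^{q-1}_{Y'}(-a)\longrightarrow\omega^q_Y|_{Y'}\longrightarrow\omega^q_{Y'}\longrightarrow0.$$
By induction on $q$, we obtain $H^i(Y',\omega^q_{Y'}(-ta))=0$ for $i+q<d-1$ and $t\ge1$. The kernel of the surjection $\omega^q_Y\to\omega^q_{Y'}$ is an extension of $\omega^{q-1}_{Y'}(-a)$ by $\omega^q_Y(-a)$. This proves the assertion for $\omega^q$.

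The Cartier operator $\rm C$ gives exact sequences (\cite{Hy})
\begin{gather*}
0\to B^q\to Z^q\xrightarrow{\rm C}\omega^q\to0,\qquad
0\to Z^q\to\omega^q\to B^{q+1}\to0,\\
0\to\omega^q_{\log}\to Z^q\xrightarrow{1-{\rm C}}\omega^q\to0.
\end{gather*}
Starting from $B^0=0$, the first two prove the assertions for $Z^q$ and $B^q$ by induction on $q$. The third then proves it for $\omega^q_{\log}$.

2. This follows from (\ref{eqvan}) and the Artin-Schreier sequence on each $Y^{(\alpha)}$.
\qed

\begin{pr}\label{prLef}
Assume that $d\ge4$ and that $K$ contains a primitive $p$-th root of unity. Let $X'$ be a transversal hypersurface of degree $a\ge a_0$.

1. The restriction map $H^3_Y(X,\fT_n(1))\to H^3_{Y'}(X',\fT_n(1))$ is surjective.

2. Let $z$ be a linear combination of \'etale points of $X'$. If its class in $H^{2d}(X,\fT_n(d))$ is zero, then so is its class in $H^{2d-2}(X',\fT_n(d-1))$.
\end{pr}
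{\it Proof.}
1. Let $\Phi_n$ be the mapping fiber of $R\Gamma_Y(X,\fT_n(1))\to R\Gamma_{Y'}(X',\fT_n(1))$. It is enough to show $H^4(\Phi_n)=0$. By (T2), we have distinguished triangles $\Phi_1\to\Phi_n\to\Phi_{n-1}$, so we may take $n=1$. We identify $\mu_p$ with $\mu_p^{\otimes q}$ and put ${\cal M}^q=i^*R^qj_*\mu_p^{\otimes q}$. By (T2) again, it is enough to show
\begin{equation}
H^2(Y,Y';\nu)=H^1(Y,Y';{\cal M}^2)=H^0(Y,Y';{\cal M}^3)=0.
\label{eqthree}
\end{equation}

By the theorem of Bloch-Kato \cite{BK} and Hyodo \cite{Hy}, recalled in \cite{Sa} \S3.3, the sheaf ${\cal M}^q$ has a finite filtration whose graded quotients are among
$$\omega^q_{\log},\quad\omega^{q-1}_{\log},\quad\omega^{q-1}/B^{q-1},\quad\omega^{q-1}/Z^{q-1},\quad\omega^{q-2}/Z^{q-2}.$$
The filtration and these identifications are defined by symbols, so they are compatible with the restriction to $X'$. By Lemma \ref{lmrel}.1, we get $H^i(Y,Y';{\cal M}^q)=0$ for $i+q<d$. Together with Lemma \ref{lmrel}.2, this proves (\ref{eqthree}), since $d\ge4$.

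2. Every $\beta'\in H^3_{Y'}(X',\fT_n(1))$ is the restriction of a class $\beta$ on $X$, by 1. By the formula in (T1), the pairing of $z$ with $\beta'$ equals its pairing with $\beta$, which is zero. We conclude by the duality (T1) on $X'$.
\qed

\subsection{Injectivity}

\begin{thm}\label{thmmain}
Let $K$ be a finite extension of ${\mathbb Q}_p$ and let $X$ be a projective strictly semistable scheme of relative dimension $d\ge1$ over $\cO_K$. Let $n\ge1$.

1. If $p$ is odd or if $d\le2$, the cycle class map
$$\cl:\CH_1(X)/p^n\longrightarrow H^{2d}(X,\fT_n(d))$$
is an isomorphism.

2. If $p=2$ and $d\ge3$, it is surjective and its kernel is killed by $2$.
\end{thm}
{\it Proof.}
The surjectivity is (T3). For $d=1$, the injectivity follows from the Kummer sequence, by (T2). For $d=2$, it is Proposition \ref{prfact}. We assume $d\ge3$ and show, for any $p$, that an element $z$ of the kernel satisfies $2z=0$.

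We reduce to the case where $K$ contains $\mu_p$ and $z$ is a linear combination of pairwise disjoint \'etale points. Put $K'=K(\mu_p)$. By \cite{Ha}, there is a projective morphism $\widetilde X\to X\otimes\cO_{K'}$, which is an isomorphism on the generic fiber, such that $\widetilde X$ is strictly semistable over $\cO_{K'}$. The scheme $X\otimes\cO_{K'}$ is regular in codimension $1$. Hence the morphism is an isomorphism over a neighborhood of the inverse image of some dense open subset $U\subset Y$.

By Lemma \ref{lmmove}, we may assume that $z$ is a linear combination of pairwise disjoint \'etale points with closed points in $U$. If enlarging $K$ disconnects $\widetilde X$, we keep one component; the degree of $K'$ over $K$ still divides $p-1$. The pull-back $\tilde z$ of $z$ to $\widetilde X$ is again a linear combination of pairwise disjoint \'etale points. By (T4) and Lemma \ref{lmkappa}.1, its class is the pull-back of $\cl(z)$, and hence is zero. The push-forward of $\tilde z$ is $[K':K]\cdot z$. Since $[K':K]$ is prime to $p$, we may replace $(X,z)$ by $(\widetilde X,\tilde z)$.

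We now argue by induction on $d$. The case $d=3$ is Proposition \ref{prfact}. Let $d\ge4$. The support of $z$ is \'etale over $\cO$, so its closed fiber is a reduced finite set of smooth points of $Y$. By (B), for $a\ge a_0$ large, a general section of $\cO(a)$ vanishing on the support defines a transversal hypersurface $X'$. By Proposition \ref{prLef}.2, the cycle $z$ lies in the kernel of the cycle class map of $X'$. By induction, $2z=0$ in $\CH_1(X')/p^n$, and hence in $\CH_1(X)/p^n$.
\qed

\begin{cor}\label{corKEW}
Assume $d\ge2$, and assume that $p$ is odd if $d\ge3$. For every integer $m>ne+e/(p-1)$, there is an isomorphism
$$\CH_1(X)/p^n\longrightarrow H^d(Y_{\rm Nis},K^{\rm M}_{d,X_m}/p^n)$$
sending an \'etale point $Z$ to the image of $\kappa(Z)$.
\end{cor}
{\it Proof.}
The kernel of ${\cal K}\to K^{\rm M}_{d,X_m}$ at $y$ is generated by the symbols with an entry in $1+\pi^m\cO^h_{X,y}$. Such an entry is a $p^n$-th power by Hensel's lemma. Thus $H/p^n=H_m/p^n$, and the assertion follows from Theorem \ref{thmmain} and Lemmas \ref{lmH} and \ref{lmkappa}.1.
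\qed

\begin{cor}\label{corCH0}
Assume that $p$ is odd or that $d\le2$.

1. There is an exact sequence
$$\CH_1(Y)/p^n\longrightarrow H^{2d}(X,\fT_n(d))\longrightarrow\CH_0(X_K)/p^n\longrightarrow0.$$
In particular, $\CH_0(X_K)/p^n$ is finite.

2. The pairing in {\rm (T1)} identifies ${\rm Hom}(\CH_0(X_K),\Z/p^n)$ with the subgroup of $H^3_Y(X,\fT_n(1))$ orthogonal to the classes of all curves in $Y$.
\end{cor}
{\it Proof.}
Combine Theorem \ref{thmmain} and (T1) with the localization sequence $\CH_1(Y)\to\CH_1(X)\to\CH_0(X_K)\to0$.
\qed

\begin{thebibliography}{99}
\bibitem{AMMN} B.~Antieau, A.~Mathew, M.~Morrow, T.~Nikolaus, {\em On the Beilinson fiber square}, Duke Math.\ J.\ 171 (2022).
\bibitem{BM} B.~Bhatt, A.~Mathew, {\em Syntomic complexes and $p$-adic \'etale Tate twists}, Forum Math.\ Pi 11 (2023).
\bibitem{BK} S.~Bloch, K.~Kato, {\em $p$-adic \'etale cohomology}, Publ.\ Math.\ IH\'ES 63 (1986).
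\bibitem{CHK} J.-L.~Colliot-Th\'el\`ene, R.~Hoobler, B.~Kahn, {\em The Bloch-Ogus-Gabber theorem}, Fields Inst.\ Commun.\ 16 (1997).
\bibitem{EW} H.~Esnault, O.~Wittenberg, {\em On the cycle class map for zero-cycles over local fields}, with an appendix by S.~Bloch, Ann.\ Sci.\ \'Ec.\ Norm.\ Sup\'er.\ 49 (2016).
\bibitem{Fu} W.~Fulton, {\em Intersection theory}, 2nd ed., Springer, 1998.
\bibitem{GLL} O.~Gabber, Q.~Liu, D.~Lorenzini, {\em The index of an algebraic variety}, Invent.\ Math.\ 192 (2013).
\bibitem{GS} M.~Gros, N.~Suwa, {\em La conjecture de Gersten pour les faisceaux de Hodge-Witt logarithmique}, Duke Math.\ J.\ 57 (1988).
\bibitem{Ha} U.~Hartl, {\em Semi-stability and base change}, Arch.\ Math.\ 77 (2001).
\bibitem{Hy} O.~Hyodo, {\em A note on $p$-adic \'etale cohomology in the semi-stable reduction case}, Invent.\ Math.\ 91 (1988).
\bibitem{JS} U.~Jannsen, S.~Saito, {\em Kato homology of arithmetic schemes and higher class field theory over local fields}, Doc.\ Math., Extra Volume Kato (2003).
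\bibitem{KS} K.~Kato, S.~Saito, {\em Global class field theory of arithmetic schemes}, Contemp.\ Math.\ 55 (1986).
\bibitem{KEW} M.~Kerz, H.~Esnault, O.~Wittenberg, {\em A restriction isomorphism for cycles of relative dimension zero}, Camb.\ J.\ Math.\ 4 (2016).
\bibitem{Le} M.~Levine, {\em Bloch's formula for singular surfaces}, Topology 24 (1985).
\bibitem{Lu} M.~L\"uders, {\em Algebraization for zero-cycles and the $p$-adic cycle class map}, Math.\ Res.\ Lett.\ 26 (2019).
\bibitem{LM} M.~L\"uders, M.~Morrow, {\em Milnor $K$-theory of $p$-adic rings}, J.\ Reine Angew.\ Math.\ 796 (2023).
\bibitem{SS1} S.~Saito, K.~Sato, {\em A finiteness theorem for zero-cycles over $p$-adic fields}, Ann.\ of Math.\ 172 (2010).
\bibitem{SS2} S.~Saito, K.~Sato, {\em Zero-cycles on varieties over $p$-adic fields and Brauer groups}, Ann.\ Sci.\ \'Ec.\ Norm.\ Sup\'er.\ 47 (2014).
\bibitem{Sa} K.~Sato, {\em $p$-adic \'etale Tate twists and arithmetic duality}, Ann.\ Sci.\ \'Ec.\ Norm.\ Sup\'er.\ 40 (2007).
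\bibitem{Su} N.~Suwa, {\em A note on Gersten's conjecture for logarithmic Hodge-Witt sheaves}, $K$-Theory 9 (1995).
\bibitem{TT} R.~W.~Thomason, T.~Trobaugh, {\em Higher algebraic $K$-theory of schemes and of derived categories}, The Grothendieck Festschrift III, Birkh\"auser, 1990.
\end{thebibliography}

\end{document}
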